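\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\begin{center}{\Large\bf A uniqueness problem for Poincar\'e invariant point processes}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}
\noindent
Let $X$ be the $d$-dimensional Minkowski space. A sprinkling is a Poincar\'e invariant point process in $X$ of finite intensity. Causal set theory uses the Poisson sprinkling, and Dowker and Sorkin left open how much generality is lost by this choice. We prove that, for $d\ge3$, invariance alone forces independence: conditionally on its tail $\sigma$-algebra, every sprinkling is the union of a homogeneous Poisson process and an independent thinning of a fixed countable set. The second component is absent, so that the sprinkling is mixed Poisson, if the correlation functions are bounded by $C^nn!$, if the specific relative entropy is finite, or if the process is Gibbsian. No continuity or decay of correlations is assumed. For $d=2$, the criterion in terms of correlation functions fails. We also show that, for $d\ge3$, the diffuse part of an invariant random measure of finite intensity is a multiple of Lebesgue measure.
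}

\section{Introduction}

Let $X=\R^d$, $d\ge2$, be equipped with the Minkowski form
$$\langle x,y\rangle=-x_0y_0+x_1y_1+\dots+x_{d-1}y_{d-1}.$$
Let $H=SO_0(1,d-1)$ be the connected Lorentz group and $G=H\ltimes X$ the Poincar\'e group. We write $|x|$ for the Euclidean norm, $B_R$ for the Euclidean ball of radius $R$ about the origin, and $\vol$ for Lebesgue measure.

Denote by $\Gamma$ the space of locally finite subsets $\gamma\subset X$, identified with their counting measures. A {\it point process} is a Borel probability measure $\mu$ on $\Gamma$, and $\E$ denotes expectation. We call $\mu$ a {\it sprinkling} if it is $G$-invariant and $\E\,\#(\gamma\cap B_1)<\infty$. Homogeneous Poisson processes are sprinklings. So are the {\it mixed Poisson processes}, in which the intensity is a random constant with finite mean.

Let us recall the role of sprinklings in causal set theory \cite{BLMS}. There, spacetime is replaced by a discrete partially ordered set, and the two are compared through a Poisson process. A principal reason for this choice is its Lorentz invariance. Bombelli, Henson and Sorkin \cite{BHS} proved that a realization cannot select a rest frame. Dowker and Sorkin \cite{DS} excluded several other kinds of symmetry breaking, by an argument that uses Poisson independence. They pointed out \cite[Section~4]{DS} that it is unclear how restrictive the Poisson assumption is, since they knew of no sprinkling that is not mixed Poisson. Lattices and quasicrystals in Minkowski space have been studied in \cite{SA,BM}.

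Invariance by itself does not give uniqueness. Indeed, the space of affine lattices of covolume one carries a probability measure invariant under $SL_d(\R)\ltimes\R^d$, see e.g.\ \cite{MS}, and this is a sprinkling. Such a configuration can, however, be reconstructed from its part outside any ball. This leads to the problem that we solve: {\it Determine in what way a sprinkling can fail to be Poisson, and decide whether this can happen within the usual regularity classes of statistical mechanics.}

To state the results, we need some more notation. The {\it correlation function} $\rho^{(n)}$, when it exists, is defined by
$$\E\sum_{\substack{x_1,\dots,x_n\in\gamma\\ \text{distinct}}}f(x_1,\dots,x_n)=\int_{X^n}f\rho^{(n)}\,dx_1\dotsm dx_n,\qquad f\ge0.$$
The {\it tail $\sigma$-algebra} is $\T:=\bigcap_R\sigma(\gamma\setminus B_R)$. Thus, a Borel function on $\Gamma$ is $\T$-measurable exactly when it is unchanged by adding or removing a point. Let $\operatorname{Ent}_R(\mu)$ be the relative entropy of the law of $\gamma\cap B_R$ with respect to the Poisson process of unit intensity in $B_R$. We abbreviate $\gamma\setminus\{x\}$ to $\gamma\setminus x$. Consider the following conditions.

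\begin{itemize}
\item[(C1)] All correlation functions exist and, for some $C\ge1$,
$$\rho^{(n)}\le C^n\,n!\,,\qquad n\in\mathbb N.$$
\item[(C2)] $\liminf_{R\to\infty}\operatorname{Ent}_R(\mu)/(R^d\log R)=0$.
\item[(C3)] $\mu$ has a Papangelou intensity, i.e., for some function $\Lambda\ge0$ and all $f\ge0$,
$$\E\sum_{x\in\gamma}f(x,\gamma\setminus x)=\E\int_Xf(x,\gamma)\Lambda(x,\gamma)\,dx.$$
\item[(C4)] $\T$ is trivial under $\mu$.
\end{itemize}

Condition (C1) is weaker than the Ruelle bound $\rho^{(n)}\le C^n$, and it holds for determinantal and permanental processes with a bounded kernel. Condition (C2) holds if the specific relative entropy is finite. Condition (C3) is the integral form of the Gibbs property, with an arbitrary interaction.

\begin{theorem}\label{main}
Let $d\ge3$. A sprinkling which satisfies any one of the conditions {\rm (C1)--(C4)} is a mixed Poisson process.
\end{theorem}

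The dimension matters: in Theorem~\ref{plane} we construct, for $d=2$, a sprinkling with $\rho^{(n)}\le n!$ which is not mixed Poisson. Our second result needs no regularity. It is a de Finetti theorem for the Poincar\'e group.

\begin{theorem}\label{structure}
Let $d\ge3$ and let $\mu$ be a sprinkling. There exist a $\T$-measurable $h\ge0$ and an at most countable, possibly empty, family of distinct $\T$-measurable points $z_l\in X$ with $\T$-measurable weights $p_l\in(0,1]$ such that, conditionally on $\T$:
\begin{itemize}
\item[(i)] the events $\{z_l\in\gamma\}$ are independent and have probabilities $p_l$;
\item[(ii)] $\gamma\setminus\{z_1,z_2,\dots\}$ is independent of these events and is a Poisson process of constant intensity $h$.
\end{itemize}
\end{theorem}

For the random lattice, $h=0$ and all $p_l=1$. We do not classify the sets $\{z_l\}$ which can occur, and we do not know whether the mere existence of correlation functions can replace (C1).

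The closest earlier results known to us concern other groups. Papangelou \cite{P} and Kallenberg \cite{K76} used invariance of conditional intensities to show that sufficiently regular stationary processes of lines and flats are Cox processes. Kallenberg \cite{K77} showed by a lattice construction that regularity is needed. Fr\k{a}czyk and Machado \cite{FM} classified the random subsets of $\mathbb Z^d$, $d\ge3$, invariant under $SL_d(\mathbb Z)\ltimes\mathbb Z^d$. They conjectured that a point process invariant under $SL_d(\R)\ltimes\R^d$ splits into a Poisson part and a quasicrystal part. This group contains $G$, so Theorem~\ref{structure} splits off the Poisson part in their setting when $d\ge3$.

The proofs proceed as follows. Seen from one of its points, a sprinkling is $H$-invariant. If it is also translation invariant, Mecke's theorem makes it mixed Poisson. Otherwise, the point is a distinguished centre of symmetry, and its position can be read from averages over distant parts of the configuration. We make this quantitative in Section~\ref{locating}, using the polynomial divergence of unipotent orbits in the manner of Ratner \cite{R}. Theorem~\ref{structure} is proved in Section~\ref{tail}. In Section~\ref{poisson} we show that a sparse sample of the configuration locates many other points more accurately than (C1) permits. Sampling is used in a similar way by Katz and Trevisan \cite{KT} for locally decodable codes. Section~\ref{further} treats random measures and the case $d=2$.

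\section{Locating a point by distant observations}\label{locating}

In Sections~\ref{locating}--\ref{poisson} we assume $d\ge3$. Let $K=SO(d-1)\subset H$ be the group of spatial rotations, with Haar probability measure $dk$. Put
$$e:=(1,1,0,\dots,0),\qquad e':=(0,0,1,0,\dots,0).$$
The {\it null rotations}
\begin{equation}\label{null}
u_rx:=x+\Big(\beta r+\frac{\alpha r^2}2\Big)e+\alpha r\,e',\qquad \alpha=-\langle x,e\rangle,\quad\beta=\langle x,e'\rangle,
\end{equation}
$r\in\R$, form a closed noncompact one-parameter subgroup of $H$. The orbit $Ke$ spans $X$. Hence we can fix $k_1,\dots,k_d\in K$ and $c>0$ such that
\begin{equation}\label{span}
\max_i|\langle k_ix,e\rangle|\ge c|x|,\qquad x\in X.
\end{equation}
The orbit $He$ is the future light cone, which generates $X$ as a group. So {\it an $H$-invariant measure on $\Gamma$ which is invariant under translation by $e$ is invariant under all translations.}

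We call a bounded Borel function $F$ on $\Gamma$ {\it quasilocal} if $F(\gamma\cup\{0\})=F(\gamma)$ and
$$\sup_\gamma|F(\gamma\cup\{y\})-F(\gamma)|\to0\quad\text{as }|y|\to\infty.$$
For such $F$, set
$$\overline F(\gamma):=\liminf_{m\to\infty}\frac1m\int_0^m\int_KF(u_rk\gamma)\,dk\,dr,$$
where $m$ runs through $\mathbb N$.

\begin{lemma}\label{ergodic}
Let $Q$ be a finite $H$-invariant measure on $\Gamma$, and let $\I$ be the $\sigma$-algebra of sets which are $H$-invariant modulo $Q$.
\begin{itemize}
\item[(i)] For $F\in L^1(Q)$ and $k\in K$, the averages $T^{-1}\int_0^TF(u_rk\gamma)\,dr$ converge $Q$-a.e.\ to the conditional expectation $Q(F\mid\I)$.
\item[(ii)] If $F$ is quasilocal, then $\overline F$ is $\T$-measurable and equals $Q(F\mid\I)$ a.e.
\item[(iii)] If $Q(0\in\gamma)=0$, every bounded $\I$-measurable function has a $\T$-measurable version.
\end{itemize}
\end{lemma}

\begin{proof}
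The group $H$ is a connected noncompact simple Lie group with finite centre. By the Howe--Moore theorem \cite{HM}, in any unitary representation of $H$, a vector fixed by a closed noncompact subgroup is fixed by $H$. So the flow $(u_r)$ has invariant $\sigma$-algebra $\I$, and (i) is Birkhoff's theorem.

The equality in (ii) follows from (i), Fubini's theorem and bounded convergence. If $y\ne0$, then $\langle ky,e\rangle\ne0$ for a.e.\ $k$, and hence $|u_rky|\to\infty$ by \eqref{null}. Thus adding $y$ does not change $\overline F$. Neither does adding the origin.

For (iii), approximate the given function within $2^{-m}$ in $L^1(Q)$ by a bounded function $F_m$ of $(\gamma\setminus0)\cap B_{R_m}$. By (ii), $\limsup_m\overline{F_m}$ is the required version.
\end{proof}

A {\it test} consists of a number $\varepsilon\in(0,1)$, a vector $e_*\in\{e,-e\}$ and Borel functions $F,F^+\ge0$ on $\Gamma$ such that
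\begin{equation}\label{test}
F(\gamma+w)\le F^+(\gamma)\quad\text{whenever }|w-e_*|\le\varepsilon.
\end{equation}
Given a test, we put $\theta:=1+\varepsilon/100$, $I_j:=[\theta^j,\theta^{j+1}]$ and
$$S_{i,j}F(\gamma):=\frac1{|I_j|}\int_{I_j}F(u_rk_i\gamma)\,dr,\qquad 1\le i\le d,\ j\in\mathbb N.$$
In the setting of Lemma~\ref{ergodic}, part (i) gives
\begin{equation}\label{limit}
S_{i,j}F\to Q(F\mid\I)\quad Q\text{-a.e.\ as }j\to\infty,\qquad F\in L^1(Q).
\end{equation}
Let $1\le j_0\le J\le\infty$. Suppose that a configuration $\eta_j$ and a number $a_j$ are given for each integer $j\in[j_0,J]$. We say that $z\in X$ {\it passes} if
\begin{equation}\label{pass}
S_{i,j}F^+(\eta_j-z)<a_j<S_{i,j}F(\eta_j-z)\quad\text{for all }i\text{ and all }j\in[j_0,J].
\end{equation}

\begin{lemma}\label{separation}
There is $\delta>0$, depending only on $d$, $\varepsilon$ and $j_0$, with the following properties.
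\begin{itemize}
\item[(i)] If $J=\infty$, distinct passing points are at distance greater than $\delta$.
\item[(ii)] If $J<\infty$ and $R\ge1$, the set of passing points in $B_R$ has volume at most $C_*R^d\theta^{-2dJ}$, where $C_*$ depends only on $d$ and $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $T_0:=\max\{\theta^{j_0},96/\varepsilon\}$, and choose $\delta\le\varepsilon/4$ with $\delta(T_0+T_0^2)<1$. It suffices to show that there are no distinct passing points $z,z'$ for which $w:=z-z'$ satisfies
$$12c^{-1}\theta^{-2J}\le|w|\le\delta.$$
Indeed, this is (i) when $J=\infty$, and (ii) follows by covering $B_R$ with cubes of diameter $\delta$.

Suppose that such points exist. By \eqref{span}, choose $i$ so that $\alpha:=-\langle k_iw,e\rangle$ satisfies $|\alpha|\ge c|w|$. Put $\beta:=\langle k_iw,e'\rangle$ and $p(r):=\beta r+\alpha r^2/2$. Let $T$ be the first positive time at which $|p|=1$. The choice of $\delta$ gives $T\ge T_0$. Since
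$$\alpha T^2=4p(T)-8p(T/2),\qquad\beta T=4p(T/2)-p(T),$$
we have $|\alpha|T^2\le12$ and $|\beta|T\le5$. In particular, $T\le\theta^J$, so $T\in I_j$ for some $j\in[j_0,J]$. Moreover, $|p'|\le29/T$ on $[0,2T]$. For $r\in I_j$ we have $|r-T|\le(\theta-1)T$, and so \eqref{null} gives
$$|u_rk_iw-p(T)e|\le|w|+29\sqrt2\,(\theta-1)+24/T\le\varepsilon.$$
Interchanging $z$ and $z'$ if necessary, we may assume that $p(T)e=e_*$. Now
$$u_rk_i(\eta_j-z')=u_rk_i(\eta_j-z)+u_rk_iw.$$
By \eqref{test}, $S_{i,j}F(\eta_j-z')\le S_{i,j}F^+(\eta_j-z)<a_j$. Hence $z'$ does not pass, a contradiction.
\end{proof}

The next lemma shows that tests detect any failure of translation invariance.

\begin{lemma}\label{elementary}
There is a countable family of tests, called elementary, with the following properties. Their functions $F,F^+$ take values in $[0,1]$ and depend only on $(\gamma\setminus0)\cap B_{R_0}$ for some $R_0$. If $Q$ is a finite $H$-invariant measure on $\Gamma$ with $Q(0\in\gamma)=0$, and $Q(F)\le Q(F^+)$ for every elementary test, then $Q$ is translation invariant.
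\end{lemma}

\begin{proof}
Choose countably many continuous functions $f\ge0$ with compact support in $X\setminus\{0,e\}$ whose Laplace functionals determine the laws of point processes in that space. Let $F(\gamma)$ be either $\exp(-\sum_{x\in\gamma}f(x))$ or one minus this function. Take $e_*=e$, any rational $\varepsilon\in(0,1)$ smaller than the distance from $e$ to the support of $f$, and
$$F^+(\gamma):=\sup_{|w-e|\le\varepsilon}F(\gamma+w).$$
These tests have the first stated property.

Letting $\varepsilon\to0$ in the assumed inequality gives $Q(F)\le Q(F(\cdot+e))$. The two choices of $F$ then give equality. Thus $\gamma$ and $\gamma+e$ have the same law in $X\setminus\{0,e\}$. Furthermore, $Q(y\in\gamma)=0$ for every $y\ne0$. Indeed, this number is constant on the orbit $Hy$, which has infinite bounded subsets, whereas $\gamma$ is locally finite. So a.e.\ neither $\gamma$ nor $\gamma+e$ contains $0$ or $e$. Hence $Q$ is invariant under translation by $e$, and therefore under all translations.
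\end{proof}

\section{Conditioning on the tail $\sigma$-algebra}\label{tail}

Let $\mu$ be a sprinkling. From now on, $Q$ denotes its {\it reduced Palm measure}. This is the finite measure on $\Gamma$ characterized by the Campbell formula
\begin{equation}\label{campbell}
\E\sum_{x\in\gamma}f\big(x,(\gamma\setminus x)-x\big)=\int_X\int_\Gamma f(x,\eta)\,dQ(\eta)\,dx,\qquad f\ge0,
\end{equation}
see \cite[Chapter~9]{LP}. Clearly, $Q(0\in\eta)=0$. Since $H$ preserves both $\mu$ and Lebesgue measure, $Q$ is $H$-invariant.

\begin{lemma}\label{mecke}
Let $E\in\T$, and assume that the restriction $Q_E$ of $Q$ to $E$ is translation invariant. Put $\gamma^E:=\{x\in\gamma\mid\gamma-x\in E\}$. Then there is a $\T$-measurable $h\ge0$ such that, conditionally on $\T$ and $\gamma\setminus\gamma^E$, the configuration $\gamma^E$ is a Poisson process of intensity $h$. In particular, if $Q$ is translation invariant, then $\mu$ is mixed Poisson.
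\end{lemma}

\begin{proof}
Let $\mathcal J$ consist of the translation invariant sets in $\T$. For $A\in\mathcal J$, formula \eqref{campbell} gives $Q(A)=\E[\chi_A\,\#(\gamma\cap[0,1]^d)]$. So, on $\mathcal J$, the measure $Q_E$ has a density $h$ with respect to $\mu$.

Let $F$ be a bounded function of the configuration in a bounded set. Then
$$\widehat F(\gamma):=\limsup_{m\to\infty}\frac1{\vol B_m}\int_{B_m}F(\gamma-x)\,dx$$
is $\mathcal J$-measurable. The ergodic theorem, applied to the translation invariant measures $Q_E$ and $h\mu$, gives
$$Q_E(F)=Q_E(\widehat F)=\E[h\widehat F]=\E[hF].$$
Thus $Q_E=h\mu$, and \eqref{campbell} becomes
$$\E\sum_{x\in\gamma^E}f(x,\gamma\setminus x)=\E\Big[h\int_Xf(x,\gamma)\,dx\Big].$$
Take $f(x,\gamma)=Y(\gamma)g(x,\gamma^E)$, where $Y\ge0$ is measurable with respect to $\T$ and $\gamma\setminus\gamma^E$. For $x\in\gamma^E$ we have $(\gamma\setminus x)^E=\gamma^E\setminus x$ and $Y(\gamma\setminus x)=Y(\gamma)$. Hence almost every conditional law $\nu$ of $\gamma^E$ satisfies
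$$\int\sum_{x\in\eta}g(x,\eta\setminus x)\,d\nu(\eta)=h\iint g(x,\eta)\,dx\,d\nu(\eta),\qquad g\ge0.$$
By Mecke's theorem \cite[Theorem~4.1]{LP}, this identity characterizes the Poisson process of intensity $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Let $\tau$ range over the countably many choices of an elementary test, a rational number $a$ and an integer $j_0\ge1$. Define
$$\psi_\tau:=\inf_{i,\ j\ge j_0}\big(\min\{S_{i,j}F-a,\ a-S_{i,j}F^+\}\big)_+ .$$

\begin{lemma}\label{finite}
The function $\psi_\tau$ is quasilocal. For $\mu$-a.e.\ $\gamma$ and every $R$,
$$\sum_{z\in B_R}\overline{\psi_\tau}(\gamma-z)<\infty.$$
\end{lemma}

\begin{proof}
Adding the origin does not change $\psi_\tau$. Adding $y\ne0$ changes $S_{i,j}F$ and $S_{i,j}F^+$ by at most the proportion of $r\in I_j$ for which $|u_rk_iy|\le R_0$. The Euclidean component of $u_rk_iy$ along $k_iy$ is a polynomial in $r$ of degree at most two, equal to $|y|$ at $r=0$. By the Remez inequality, the set of $r\in[0,T]$ where its modulus is at most $R_0$ has length $O(T(R_0/|y|)^{1/2})$. Taking $T=\theta^{j+1}$, we see that the proportion tends to zero as $|y|\to\infty$, uniformly in $i$ and $j$. So $\psi_\tau$ is quasilocal.

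By Lemma~\ref{separation} (i), the set $Z(\gamma):=\{z\mid\psi_\tau(\gamma-z)>0\}$ is $\delta$-separated. It is therefore a stationary point process of some finite intensity $\lambda_\tau$. We have
$$\sum_{z\in B_R}\overline{\psi_\tau}(\gamma-z)\le\liminf_{m\to\infty}\frac1m\int_0^m\int_K\#\big(Z(u_rk\gamma)\cap u_rkB_R\big)\,dk\,dr.$$
By the invariance of $\mu$ and Fatou's lemma, the right-hand side has expectation at most $\lambda_\tau\vol B_R$.
\end{proof}

By Lemma~\ref{ergodic} (ii), the set
$$E:=\{\eta\mid\overline{\psi_\tau}(\eta)=0\text{ for all }\tau\}$$
belongs to $\T$. The set $D(\gamma):=\{z\mid\gamma-z\notin E\}$ is the union, over $\tau$ and $m\in\mathbb N$, of the sets $\{z\mid\overline{\psi_\tau}(\gamma-z)>1/m\}$. These sets are a.s.\ locally finite by Lemma~\ref{finite}, and they are unchanged by finite modifications of $\gamma$. Their counting variables are universally measurable by the projection theorem. So each such variable agrees a.s.\ with a Borel function of $\gamma\setminus B_R$ for every $R$, and hence with a $\T$-measurable function. We can therefore enumerate $D(\gamma)$, almost surely and without repetitions, by $\T$-measurable points $z_l$.

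Let us prove (ii). We have $\overline{\psi_\tau}=Q(\psi_\tau\mid\I)$ a.e. Hence $E\in\I$, the measure $Q_E$ is $H$-invariant, and every $\psi_\tau$ vanishes $Q_E$-a.e. Suppose that $Q_E(F)>Q_E(F^+)$ for an elementary test. Then, for some rational $a$,
$$Q(F^+\mid\I)<a<Q(F\mid\I)$$
on a subset of $E$ of positive measure. By \eqref{limit}, $Q_E(\psi_\tau>0)>0$ for large $j_0$, a contradiction. So $Q_E$ is translation invariant by Lemma~\ref{elementary}. Since $\gamma^E=\gamma\setminus D(\gamma)$, Lemma~\ref{mecke} gives (ii).

To prove (i), put $p_l:=\mu(z_l\in\gamma\mid\T)$ and discard the points with $p_l=0$. Let $\gamma'$ be a conditionally independent copy of $\gamma$ given $\T$. The group $G$ preserves $\mu$ and $\T$, so it preserves the joint law of $(\gamma,\gamma')$. Therefore
$$Q'(F):=\E\sum_{x\in\gamma'\cap[0,1]^d}F(\gamma-x)$$
defines a finite $H$-invariant measure. The conditional probability
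$$\varphi(\eta\setminus0):=Q'(0\in\eta\mid\eta\setminus0)$$
is $H$-invariant a.e. By Lemma~\ref{ergodic} (iii), applied to the law of $\eta\setminus0$, we may take $\varphi$ to be $\T$-measurable. The Campbell formula for $Q'$ now gives
$$\E\sum_{x\in\gamma'}\chi_{\{x\in\gamma\}}f(x,\gamma\setminus x)=\E\sum_{x\in\gamma'}\varphi(\gamma-x)f(x,\gamma\setminus x),\qquad f\ge0.$$
Take $f(x,\gamma)=\chi_{\{x=z_l(\gamma)\}}g(\gamma)$ and integrate out $\gamma'$. On the tail event that $z_l$ is defined, we get
$$\E\big[p_l\,\chi_{\{z_l\in\gamma\}}\,g(\gamma\setminus z_l)\big]=\E\big[p_l\,\varphi(\gamma-z_l)\,g(\gamma\setminus z_l)\big].$$
The variables $p_l$ and $\varphi(\gamma-z_l)$ are $\T$-measurable, and $\T\subset\sigma(\gamma\setminus z_l)$. Hence $\mu(z_l\in\gamma\mid\gamma\setminus z_l)$ is $\T$-measurable, and so equals $p_l$. Since $\gamma\setminus z_l$ determines all the events $\{z_m\in\gamma\}$ with $m\ne l$, statement (i) follows.
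\end{proof}

\section{A characterization of mixed Poisson sprinklings}\label{poisson}

We now prove Theorem~\ref{main}, starting with the principal case.

\begin{proof}[Proof of Theorem~\ref{main} under {\rm(C1)}]
By \eqref{campbell}, the $n$-th factorial moment measure $M_n$ of $Q$ has a density bounded by $C^{n+1}(n+1)!$. A point process whose factorial moments in each bounded set are at most $c_1^nn!$, for some $c_1$, is determined by its factorial moment measures \cite[Proposition~4.12]{LP}. So, if every $M_n$ is invariant under the simultaneous translation of all variables by $e$, then $Q$ is translation invariant and Lemma~\ref{mecke} finishes the proof.

Assume that some $M_n$ is not invariant. We will derive a contradiction. There are $e_*\in\{e,-e\}$ and a continuous compactly supported $f\ge0$ on $X^n$ with $M_n(f)>M_n(f(\cdot+e_*))$. For small $\varepsilon$, the function
$$f^+(y_1,\dots,y_n):=\sup_{|w-e_*|\le\varepsilon}f(y_1+w,\dots,y_n+w)$$
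satisfies $M_n(f)>M_n(f^+)$. Let $F(\eta)$ and $F^+(\eta)$ be the sums of $f$ and $f^+$ over all $n$-tuples of distinct points of $\eta$. They form a test with $Q(F)>Q(F^+)$. Fix $R_0$ such that $f$ and $f^+$ are supported in $B_{R_0}^n$.

By \eqref{limit}, there are $a,\kappa>0$, an integer $j_1$ and a set $A$ with $\lambda:=Q(A)>0$ such that
\begin{equation}\label{margin}
S_{i,j}F^+\le a-\kappa,\quad S_{i,j}F\ge a+\kappa\qquad\text{on }A,\text{ for all }i\text{ and }j\ge j_1.
\end{equation}
The constants $C_1,C_2,\dots$ and $c_0$ below may depend on all these data, but not on $j$, $j_0$ or $J$.

Attach to the points $x$ of a configuration $\eta$ independent marks $t_x$, uniform on $[0,1]$. We keep the notation $Q$ for the measure with marks. Put
$$q_j:=\theta^{-j/(2n)},\qquad \eta^{[j]}:=\{x\in\eta\mid t_x\le q_j\}.$$

\begin{lemma}\label{sampling}
For all $i$ and $j$,
$$\int\big(q_j^{-n}S_{i,j}F(\eta^{[j]})-S_{i,j}F(\eta)\big)^2\,dQ\le C_1\,j\,\theta^{-j/2},$$
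and the same bound holds for $F^+$.
\end{lemma}

\begin{proof}
Given $\eta$, the difference has mean zero. Consider the indicators, divided by $q_j^n$, that two given $n$-tuples are retained. Their covariance is zero if the tuples have no common point, and is at most $q_j^{-n}$ otherwise. So the integral is at most
$$\frac{q_j^{-n}}{|I_j|^2}\int_{I_j}\int_{I_j}Q\Big(\sum_{\mathbf y,\mathbf y'}f(u_rk_i\mathbf y)f(u_{r'}k_i\mathbf y')\Big)\,dr\,dr',$$
where the sum is over pairs of tuples with a common point. A common point lies in $k_i^{-1}(u_{-r}B_{R_0}\cap u_{-r'}B_{R_0})$, and each of the other points lies in a set of volume $\vol B_{R_0}$. The densities of $M_1,\dots,M_{2n-1}$ are bounded. Hence the integrand is at most $C_2\vol(B_{R_0}\cap u_{r-r'}B_{R_0})$.

If $x$ and $u_sx$ both lie in $B_{R_0}$, then $|s\langle x,e\rangle|\le2R_0$ by \eqref{null}. The last volume is therefore at most $C_3/(1+|r-r'|)$. Its average over $I_j^2$ is at most $C_4j\theta^{-j}$. Since $q_j^{-n}=\theta^{j/2}$, the lemma follows.
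\end{proof}

Let $j_0\ge j_1$. Call a point $x\in\gamma$ {\it good} if $t_x>q_{j_0}$ and $x$ passes, in the sense of \eqref{pass}, with $\eta_j=\gamma^{[j]}$, $a_j=q_j^na$ and $J=\infty$. A point with $t_x>q_{j_0}$ belongs to none of these $\gamma^{[j]}$, so the samples seen from it are thinnings of the reduced Palm configuration. The bounds in Lemma~\ref{sampling} are summable in $j$. Hence \eqref{margin} and Chebyshev's inequality show that, for all large $j_0$, the good points have intensity at least $(1-q_{j_0})\lambda/2\ge\lambda/4$.

For a large integer $J$, put
$$L:=\theta^{2J},\qquad R:=L^{1-1/(8nd)},\qquad N:=\lceil\lambda\vol(B_R)/8\rceil.$$
By (C1), the second moment of $\#(\gamma\cap B_R)$ is at most $C_5R^{2d}$. By the Paley--Zygmund inequality, $B_R$ contains at least $N$ good points with probability at least some $c_0>0$.

Let $U$ be the set of all $z\in B_R$ which satisfy the inequalities \eqref{pass} for $j_0\le j\le J$, with the same $\eta_j$ and $a_j$. It contains all good points of $B_R$. By \eqref{null}, the $j$-th inequalities involve only points within distance $C_6\theta^{2j}$ of $z$, where we take $C_6\ge1$. So $U$ is determined by the finite set
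$$\zeta:=\bigcup_{j=j_0}^J\gamma^{[j]}\cap B_{R+C_6\theta^{2j}}\ \subset\ B_{2C_6L}$$
and the labels $\ell(y):=\max\{j\le J\mid t_y\le q_j\}$, $y\in\zeta$. Explicitly, $U=U(\zeta,\ell)$ is the set of points of $B_R$ which pass with $\eta_j=\{y\in\zeta\mid\ell(y)\ge j\}$. This definition makes sense for {\it every} labelled finite set, and Lemma~\ref{separation} (ii) always gives
\begin{equation}\label{small}
\vol U(\zeta,\ell)\le C_*R^dL^{-d}=C_*L^{-1/(8n)}.
\end{equation}
Here $C_*$ depends on $j_0$ but not on $J$.

The set $\zeta$ contains no good point, and
$$\E\,\#\zeta\le C_7\sum_{j=j_0}^Jq_j\big(R^d+\theta^{2jd}\big)\le C_8R^d\big(q_{j_0}+L^{-1/(8n)}\big).$$
Put $b:=1/(16n(d+1))$. By Markov's inequality, we can fix $j_0$ so large that $\#\zeta>bN$ has probability at most $c_0/2$ for all large $J$. Thus, with probability at least $c_0/2$, the configuration $\gamma$ contains a labelled set $\zeta\subset B_{2C_6L}$ of at most $bN$ points, together with $N$ further points lying in $U(\zeta,\ell)$.

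On the other hand, by (C1) and \eqref{small}, the expected number of such choices is at most
$$\sum_{m\le bN}\frac{C^{m+N}(m+N)!}{m!\,N!}\,\big(J\vol B_{2C_6L}\big)^m\big(C_*L^{-1/(8n)}\big)^N.$$
We have $(m+N)!\le2^{m+N}m!\,N!$, and $2CJ\vol B_{2C_6L}\le L^{d+1}$ for large $J$. So the sum is at most
$$(N+1)\big(2CC_*L^{-1/(16n)}\big)^N,$$
which tends to zero as $J\to\infty$. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} under {\rm(C2)}]
Assume that $\mu$ is not mixed Poisson. By Lemma~\ref{mecke}, $Q$ is not translation invariant. Let $\widetilde Q$ be obtained from $Q$ by retaining each point independently with probability $1/2$. For compactly supported $0\le g\le1$, the function $s\mapsto Q(\prod_{x\in\eta}(1-sg(x)))$ is analytic in $|s-1|<1$, and $\widetilde Q$ determines it on $(0,1/2]$. So $\widetilde Q$ determines $Q$. As thinning commutes with $G$, the measure $\widetilde Q$ is $H$-invariant but not translation invariant. By Lemma~\ref{elementary}, some elementary test has $\widetilde Q(F)>\widetilde Q(F^+)$.

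Split $\gamma$ into $\zeta$ and $\gamma\setminus\zeta$ by independent fair coins. By \eqref{limit} and \eqref{campbell}, for suitable $a$ and $j_0$, the points of $\gamma\setminus\zeta$ which pass with $\eta_j=\zeta$, $a_j=a$ and $J=\infty$ have positive intensity.

For large $R$, choose $J$ with $\theta^{2J}$ comparable to $R$ and such that the inequalities \eqref{pass}, for $z\in B_{R/2}$ and $j\le J$, involve only $\zeta\cap B_R$. Let $U\subset B_{R/2}$ be the set where they hold. By Lemma~\ref{separation} (ii), $\vol U$ is bounded by a constant $V$ independent of $R$. By the ergodic theorem, there is $c_1>0$ such that the event
$$A_R:=\big\{\#((\gamma\setminus\zeta)\cap U)\ge N\big\},\qquad N:=\lceil c_1R^d\rceil,$$
has probability at least $c_1$ for all large $R$.

For the Poisson process of unit intensity, $\gamma\setminus\zeta$ is a Poisson process independent of $\zeta$. So $A_R$ then has probability at most $V^N/N!$. The independent coins do not change relative entropy. Applying the entropy inequality to $A_R$, we obtain
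$$\operatorname{Ent}_R(\mu)\ge c_1\log(N!/V^N)-\log2\ge c_2R^d\log R$$
for some $c_2>0$ and all large $R$. Hence (C2) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} under {\rm(C3)} or {\rm(C4)}]
It suffices to show that the family $(z_l)$ in Theorem~\ref{structure} is a.s.\ empty. In (C3), take $f(x,\gamma)$ to be the indicator that $x$ is one of the points $z_l(\gamma)$. The right-hand side is zero. The left-hand side is $\E\sum_lp_l$, because $z_l(\gamma\setminus x)=z_l(\gamma)$. Under (C4), the measure
$$\E[\gamma\mid\T]=h\vol+\sum_lp_l\delta_{z_l}$$
equals the intensity measure of $\mu$, which has no atoms.
\end{proof}

\section{Random measures and the Minkowski plane}\label{further}

The lemmas of Section~\ref{locating} also show that no invariant random measure of finite intensity has a singular continuous part.

\begin{corollary}
Let $d\ge3$, and let $\xi$ be a random Radon measure on $X$ with $G$-invariant law and finite intensity. Then $\xi$ is a.s.\ the sum of a multiple of Lebesgue measure and a purely atomic measure.
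\end{corollary}

\begin{proof}
The diffuse part of $\xi$ again has a $G$-invariant law, so we may assume that $\xi$ is diffuse. Its Palm measure $P(F):=\E\int_{[0,1]^d}F(\xi-x)\,d\xi(x)$ is finite and $H$-invariant. Formula \eqref{limit} and Lemma~\ref{separation} hold, with the same proofs, for Radon measures in place of configurations.

Let $F(\eta)$ be $\exp(-\int f\,d\eta)$ or one minus this function, where $f\ge0$ is continuous with compact support. Define $F^+$ as in Lemma~\ref{elementary}. If $P(F)>P(F^+)$, then by \eqref{limit} and the Campbell formula, with positive probability $\xi$ charges the set of points which pass with $\eta_j=\xi$, $J=\infty$ and suitable $a_j=a$ and $j_0$. This set is countable by Lemma~\ref{separation} (i), which contradicts diffuseness. So $P(F)\le P(F^+)$, and letting $\varepsilon\to0$ shows, as before, that $P$ is translation invariant.

The first part of the proof of Lemma~\ref{mecke}, with $\mathcal J$ the translation invariant $\sigma$-algebra, now shows that $P$ has a translation invariant density $h$ with respect to the law of $\xi$. The Campbell formula gives $\E[Y\xi(B)]=\E[Yh]\vol B$ for all Borel sets $B$ and all functions $Y\ge0$ of $\xi$. Hence $\xi=h\vol$ a.s.
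\end{proof}

Finally, we turn to $d=2$, where there are no null rotations. The example below is a stationary version of a scrambled binary net \cite{O}. The description of such nets by signs attached to dyadic rectangles is due to Bilyk and Feldheim \cite{BF}.

\begin{theorem}\label{plane}
For $d=2$, there is a sprinkling with $\rho^{(n)}\le n!$ for all $n$ which is not mixed Poisson.
\end{theorem}

\begin{proof}
Use light-cone coordinates $(s,t)$, in which volume is $ds\,dt$ and the boosts are $(s,t)\mapsto(as,t/a)$, $a>0$. A dyadic system is a nested family of partitions of $\R$ into half-open intervals of length $2^j$, $j\in\mathbb Z$. These systems are parametrized by the compact group $\varprojlim\R/2^j\mathbb Z$. Its Haar measure is invariant under translations of $\R$ and under dilation by $2$. In almost every system, each bounded set lies in a single interval. Fix two systems with this property, one for each coordinate.

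To each dyadic rectangle $W$ of area $2$, assign an independent fair sign. The sign selects one of the two pairs of diagonally opposite quarters of $W$. Let $\gamma$ consist of those points which lie in a selected quarter of every such $W$ containing them.

Consider a point of a given dyadic unit square. The rectangles of shape $2^{-j}\times2^{j+1}$, $j=0,1,\dots$, successively prescribe the binary digits of its first coordinate. The transposed shapes prescribe the digits of its second coordinate. Each digit uses a new sign. So the square a.s.\ contains exactly one point of $\gamma$, which is uniformly distributed. The same argument applies to every dyadic rectangle of area $1$. In particular, each $W$ contains exactly two points, and they lie in different halves of $W$ in both coordinates.

For a set of $n$ points of $\gamma$, let $v$ be the number of rectangles $W$ containing two of them. We claim that
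\begin{equation}\label{count}
2^v\le n!\,.
\end{equation}
This is clear for $n=1$. For $n\ge2$, the first coordinates of the points are distinct, since otherwise two points would share a dyadic rectangle of area $1$. Let $I$ be the smallest dyadic interval containing all first coordinates, and let its halves contain $n_1,n_2\ge1$ of them. A rectangle $W$ which contains one point from each group must have first side $I$. Such rectangles are disjoint, so there are at most $\min\{n_1,n_2\}$ of them. By induction,
$$2^v\le2^{\min\{n_1,n_2\}}\,n_1!\,n_2!\le n!\,.$$

Now let $\Delta_1,\dots,\Delta_n$ be dyadic squares of side $2^{-m}$, $m\ge1$. The $n$-th factorial moment measure of $\Delta_1\times\dots\times\Delta_n$ vanishes if two of them lie in the same unit square. Otherwise, it is the probability that each $\Delta_l$ contains a point. This event prescribes $2m$ signs for each $l$. If it has positive probability, consider a realization in which it occurs. No sign is prescribed by three squares, and the number $v'$ of signs prescribed by two squares satisfies $2^{v'}\le n!$ by \eqref{count}. The probability is therefore
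$$2^{-2mn+v'}\le n!\prod_{l=1}^n\vol\Delta_l.$$
Hence the correlation functions exist and $\rho^{(n)}\le n!$.

Choose now the two dyadic systems independently according to Haar measure. The resulting law is invariant under translations and under the boost with $a=2$. Then apply the boost with $a=2^\omega$, where $\omega$ is independent and uniform on $[0,1]$. This gives a $G$-invariant law. Both averaging steps preserve the bound $\rho^{(n)}\le n!$. The process has intensity one, and the number of its points in $B_1$ is bounded by a constant. So it is not mixed Poisson.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} Bilyk, D., Feldheim, N.: The two-dimensional small ball inequality and binary nets. arXiv:1511.07326.

\bibitem{BHS} Bombelli, L., Henson, J., Sorkin, R.D.: Discreteness without symmetry breaking: a theorem. Modern Phys. Lett. A 24 (2009), 2579--2587.

\bibitem{BLMS} Bombelli, L., Lee, J., Meyer, D., Sorkin, R.D.: Space-time as a causal set. Phys. Rev. Lett. 59 (1987), 521--524.

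\bibitem{BM} Boyle, L., Mygdalas, S.: Spacetime quasicrystals. arXiv:2601.07769.

\bibitem{DS} Dowker, F., Sorkin, R.D.: Symmetry-breaking and zero-one laws. Classical Quantum Gravity 37 (2020), 155007; arXiv:1909.06070.

\bibitem{FM} Fr\k{a}czyk, M., Machado, S.: $\mathrm{ASL}_n(\mathbb Z)$ invariant random subsets of $\mathbb Z^n$. arXiv:2605.16921.

\bibitem{HM} Howe, R.E., Moore, C.C.: Asymptotic properties of unitary representations. J. Funct. Anal. 32 (1979), 72--96.

\bibitem{K76} Kallenberg, O.: On the structure of stationary flat processes. Z. Wahrsch. Verw. Gebiete 37 (1976), 157--174.

\bibitem{K77} Kallenberg, O.: A counterexample to R.~Davidson's conjecture on line processes. Math. Proc. Cambridge Philos. Soc. 82 (1977), 301--307.

\bibitem{KT} Katz, J., Trevisan, L.: On the efficiency of local decoding procedures for error-correcting codes. Proc. 32nd ACM Symposium on Theory of Computing (2000), 80--86.

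\bibitem{LP} Last, G., Penrose, M.: Lectures on the Poisson process. Cambridge University Press, Cambridge, 2017.

\bibitem{MS} Marklof, J., Str\"ombergsson, A.: The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems. Ann. of Math. 172 (2010), 1949--2033.

\bibitem{O} Owen, A.B.: Randomly permuted $(t,m,s)$-nets and $(t,s)$-sequences. Monte Carlo and quasi-Monte Carlo methods in scientific computing, pp.~299--317, Springer, New York, 1995.

\bibitem{P} Papangelou, F.: The conditional intensity of general point processes and an application to line processes. Z. Wahrsch. Verw. Gebiete 28 (1974), 207--226.

\bibitem{R} Ratner, M.: Horocycle flows, joinings and rigidity of products. Ann. of Math. 118 (1983), 277--313.

\bibitem{SA} Saravani, M., Aslanbeigi, S.: On the causal set--continuum correspondence. Classical Quantum Gravity 31 (2014), 205013; arXiv:1403.6429.

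\end{thebibliography}
\end{document}
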